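# Recursive renormalisation and the scaling limit of the three-dimensional lattice Yang–Mills–Higgs dynamic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Langevin dynamic of lattice Yang–Mills–Higgs theory on the three-dimensional torus has a continuum limit. The result holds for every compact structure group and smooth initial data, up to the explosion time of the limit. The gauge field needs no counterterm, the Higgs field needs only a mass, and the limit does not depend on the plaquette action. The proof renormalises the lattice force recursively and identifies the remaining finite mass by gauge covariance.

**Contents.** 1 Introduction. 2 Lattice gauge dynamics. 3 Renormalised forces. 4 Link with the solution. 5 The mass of the gauge field. 6 Examples of lattice models. A The discrete heat kernel.

## 1 Introduction

Regularity structures [Hai], completed by [BHZ, CH, BCCH], give local solutions to a large class of singular SPDEs. A prominent example is the stochastic quantisation equation of Yang–Mills–Higgs theory on $\mathbb T^3$:

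$$
\begin{aligned}
\partial_tA_i&=\Delta A_i+[A_j,2\partial_jA_i-\partial_iA_j+[A_j,A_i]]-\mathbf B((\partial_i\Phi+A_i\Phi)\otimes\Phi)+\lambda\xi_i,\\
\partial_t\Phi&=\Delta\Phi+2A_j\partial_j\Phi+A_j^2\Phi-|\Phi|^2\Phi+\lambda\xi_\Phi .
\end{aligned}\tag{1.1}
$$

Here $A$ is a connection, $\Phi$ is a Higgs field, $\mathbf B$ is a bilinear form and $\xi$ is space-time white noise. We abbreviate (1.1) as $\partial_tu=\Delta u+\mathcal N(u)+\lambda\xi$ with $u=(A,\Phi)$.

The theory solves such equations by mollifying the noise and adding counterterms. For (1.1) this was done in [CCHS24], after the two-dimensional case [CCHS22]. Mollification breaks gauge invariance. The gauge field therefore acquires a divergent mass, whose finite part must be tuned to restore the symmetry.

Gauge theories are usually defined through another regularisation, the lattice, which keeps the symmetry and leaves no room for such a mass. The general theorems above do not cover it. The discrete frameworks of [HM, EH] leave the stochastic estimates to be proved for each equation, as in [BN]. Chevyrev and Shen [CS23] obtained the scaling limit of the lattice Yang–Mills dynamic in two dimensions. In [CS25] they proved uniqueness of the gauge covariant mass in three dimensions, and named the three-dimensional lattice limit as an open problem. Chevyrev, Qu and Shen [CQS] recently treated the group $U(1)$ without Higgs field, where the limit is the linear stochastic heat equation.

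The aim of this paper is to obtain this limit for all compact groups, with or without a Higgs field, from smooth initial data. We show in Theorem 2.1 that the lattice dynamic converges to a renormalised solution of (1.1) which is the same for all plaquette actions. For pure Yang–Mills theory the lattice dynamic converges as it stands.

Our starting point is the formula $\Pi^M=\Pi^{M^\circ}R$ of [Bru], which builds a renormalised model by renormalising at the root of a tree, multiplying, integrating and repeating. This procedure makes sense on a lattice. We use it in a form where the trees are already summed:

$$F_\mu[\phi]=F\big[\phi+K_\mu F_\mu[\phi]\big].\tag{1.2}$$

Here $F$ is the force with its counterterms and $K_\mu$ is convolution with the heat kernel truncated at scale $\mu$. Differentiating (1.2) in $\mu$ gives the flow equation of Duch [Duc], which continues the work of Kupiainen [Kup]. The flow equation and the remainder equation of Section 4 are taken from Duch's approach. See [BM] for its link with renormalised models and [DGR] for its use on a lattice.

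Three further ingredients are needed.

- A Doss–Sussmann transformation [Dos, Sus], restarted at the lattice time scale, turns the group-valued SDE into a random ODE with finite-range coefficients and all the lattice symmetries.
- Finite range makes the stochastic estimates short. They remain valid when the noise is switched on and off, which gives access to time slices and to Wilson loops smoothed by the gradient flow, as in [Lüs, CC, CCHS24].
- Gauge covariance determines the one finite parameter that the estimates leave free. The idea of bounding renormalisation constants by a small noise limit comes from [CCHS24]. The idea of identifying a lattice limit through Wilson loops and uniqueness of the covariant mass comes from [CS23, CS25]. We give a direct argument based on holomorphy in the mass.

The paper is organised as follows. Section 2 introduces the lattice dynamic, states the main theorem and gives the pathwise formulation. In Section 3 we construct the renormalised forces and prove their convergence. Section 4 deduces convergence of solutions. In Section 5 we determine the mass of the gauge field and prove the main theorem. Section 6 lists some examples, and the appendix contains the kernel estimates.

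## 2 Lattice gauge dynamics

In this section we state the main result. We then write the lattice equation and the mollified equation in a common form.

### 2.1 Notation and main result

Let $G\subset U(N)$ be a compact Lie group, with an Ad-invariant inner product on its Lie algebra $\mathfrak g$. Let $\mathbb V$ be a Euclidean space, possibly $\{0\}$, on which $G$ acts orthogonally. We set

$$E=\mathfrak g^3\oplus\mathbb V,\qquad \mathfrak M=\mathrm{End}_G(\mathfrak g)\oplus\mathrm{End}_G(\mathbb V),\qquad \langle\mathbf B(v\otimes v'),X\rangle=\langle v,Xv'\rangle .$$

Elements $m=(m_A,m_\Phi)$ of $\mathfrak M$ act on $E$ componentwise and are called masses.

Let $1/\varepsilon\in\mathbb N$. A configuration on $\varepsilon\mathbb Z^3/\mathbb Z^3$ consists of $U_{xy}=U_{yx}^{-1}\in G$ for neighbours $x\sim y$ and of $\Phi_x\in\mathbb V$. Gauge transformations act by $U_{xy}\mapsto g_xU_{xy}g_y^{-1}$ and $\Phi_x\mapsto g_x\Phi_x$.

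A *plaquette action* is a smooth class function $\mathfrak s$ on $G$ with $\mathfrak s(g^{-1})=\mathfrak s(g)$ and $\mathfrak s(e^X)=\frac12|X|^2+O(|X|^4)$. With $U_p$ the holonomy around a plaquette, we set

$$S^\varepsilon=\varepsilon^{-1}\sum_p\mathfrak s(U_p)+\frac\varepsilon2\sum_{\{x,y\}:\,x\sim y}|U_{xy}\Phi_y-\Phi_x|^2+\frac{\varepsilon^3}4\sum_x|\Phi_x|^4 .$$

Let $\mathrm{Log}:G\to\mathfrak g$ be smooth, Ad-equivariant, odd under inversion and equal to the logarithm near $1$. Put $\omega_x=-\varepsilon^{-2}\sum_{y\sim x}\mathrm{Log}\,U_{xy}$. The dynamic is

$$
\begin{aligned}
dU_{xy}&=\big(-\varepsilon^{-1}\nabla_{xy}S^\varepsilon+\omega_xU_{xy}-U_{xy}\omega_y\big)dt+\tfrac{\lambda}{\sqrt{2\varepsilon}}\big(\circ dB_{xy}\,U_{xy}-U_{xy}\circ dB_{yx}\big),\\
d\Phi_x&=\big(-\varepsilon^{-3}\nabla_xS^\varepsilon+\omega_x\Phi_x+c^\varepsilon\Phi_x\big)dt+\lambda\varepsilon^{-3/2}dB_x .
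\end{aligned}\tag{2.1}
$$

The $B_{xy}$, one for each ordered pair, and the $B_x$ are independent standard Brownian motions in $\mathfrak g$ and $\mathbb V$. The Higgs mass is $c^\varepsilon\in\mathrm{End}_G(\mathbb V)$. Without $\omega$, this is the usual Langevin dynamic. The terms with $\omega$ form the DeTurck term, and they do not affect the law of the gauge orbits (Proposition 5.2).

A *site* $e$ is a vertex or a positively oriented edge, and $\bar e$ is its midpoint. A lattice field takes values in $\mathbb V$ on vertices and in $\mathfrak g$ on edges. A function $\phi:\mathbb T^3\to E$ defines a lattice field $\phi_e$ by evaluating the appropriate component at $\bar e$. A lattice field $v$ defines the distribution $\varepsilon^3\sum_ev_e\delta_{\bar e}$. The discrete Laplacian $\Delta_\varepsilon$ acts on each of the four components. We write $u^\varepsilon=(\varepsilon^{-1}\mathrm{Log}\,U,\Phi)$, and we start (2.1) from $u^\varepsilon_e(0)=(u_0)_e$ with $u_0\in C^\infty(\mathbb T^3,E)$.

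The noises are coupled as follows. Let $\xi$ be an $E$-valued white noise and let $Q_e$ be the cube of side $\varepsilon$ centred at $\bar e$. The increments over $[s,t]$ of $B_x$ and of $(B_{xy}-B_{yx})/\sqrt2$ are the appropriate components of $\varepsilon^{-3/2}\xi([s,t]\times Q_e)$. The sums $B_{xy}+B_{yx}$ are independent of $\xi$.

We fix $\kappa\in(0,1/400]$, write $t_\varepsilon=\varepsilon^2\lfloor t/\varepsilon^2\rfloor$, and use the lattice version of the $\mathcal C^{-1/2-4\kappa}$ distance,

$$\|v;u\|_\varepsilon=\sup_{\varepsilon^2\le s\le1}s^{1/4+2\kappa}\max_e\big|(e^{s\Delta_\varepsilon}v)_e-(e^{s\Delta}u)_e\big| .$$

A *mollifier* is a function $\rho\in C_c^\infty(\mathbb R^4)$ of integral one which is invariant under the symmetries of the cube. Its parabolic rescaling is $\rho^\varepsilon$.

**Theorem 2.1.** *Let $\lambda>0$, $m_\Phi\in\mathrm{End}_G(\mathbb V)$ and $u_0\in C^\infty(\mathbb T^3,E)$. There are a random time $T^*\in(0,\infty]$ and random distributions $u(t)$, $t<T^*$, which are functions of $\xi$, such that the following holds for every $t\ge0$. The limits are in probability on the event $\{t<T^*\}$.*

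1. *For every $\mathfrak s$ and $\mathrm{Log}$ there are deterministic $c_2^\varepsilon,c_4^\varepsilon\in\mathrm{End}_G(\mathbb V)$ such that the solution of (2.1) with $c^\varepsilon=\lambda^2c_2^\varepsilon+\lambda^4c_4^\varepsilon+m_\Phi$ satisfies*
$$\|u^\varepsilon(t_\varepsilon);u(t)\|_\varepsilon\to0 .$$

2. *For every mollifier there are deterministic $C^\varepsilon\in\mathfrak M$ such that the solution of*
$$\partial_tv=\Delta v+\mathcal N(v)+C^\varepsilon v+\lambda\rho^\varepsilon*\xi,\qquad v(0)=u_0,$$
*satisfies $v(t)\to u(t)$ in $\mathcal C^{-1/2-4\kappa}$.*

3. *Let $U^\varepsilon(t,s)$ be obtained from $U(t_\varepsilon)$ by running the gradient flow of $\varepsilon^{-2}\sum_p\mathfrak s(U_p)$ for a time $s>0$. Let $\gamma^\varepsilon$ be lattice loops of bounded length converging uniformly to a loop $\gamma$. There is a random $S_t^*>0$ such that, on $\{s<S_t^*\}$, the Wilson loop of $U^\varepsilon(t,s)$ along $\gamma^\varepsilon$ converges. The limit does not depend on $\mathfrak s$ or $\mathrm{Log}$. The joint law of these Wilson loops is unchanged if $\omega$ is removed from (2.1).*

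**Remark 2.2.** The time $T^*$ is an explosion time. If it is finite, the space-time $\mathcal C^{-1/2-2\kappa}$ norm of the solution diverges at $T^*$ (Proposition 4.4). We do not treat rough initial data or invariant measures.

By part 2, the limit is a renormalised solution of the equation studied in [CCHS24], and Section 5 singles out its mass by gauge covariance. In view of [CS25] it should be the gauge covariant process of [CCHS24]. We do not carry out the comparison of the two normalisations, and our proof uses no result from those papers.

### 2.2 A pathwise formulation

We first take $c^\varepsilon=0$ and pass to the variables $t/\varepsilon^2$, $x/\varepsilon$ and $\varepsilon\Phi$. Then (2.1) becomes the same system on the unit lattice, with $\lambda$ replaced by $h=\lambda\sqrt\varepsilon$. We call its drift $b$. On each interval $[n,n+1]$, let $V_{xy}$ solve $dV_{xy}=\frac h{\sqrt2}\circ dB_{xy}\,V_{xy}$ with $V_{xy}(n)=1$, and set

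$$
\begin{aligned}
X_{xy}&=\mathrm{Log}\,V_{xy}(n+1),& Z_{xy}(t)&=V_{xy}(t)\,e^{-(t-n)X_{xy}},\\
X_x&=h\big(B_x(n+1)-B_x(n)\big),& Z_x(t)&=h\big(B_x(t)-B_x(n)\big)-(t-n)X_x .
\end{aligned}
$$

As long as the $V_{xy}$ stay close to $1$, the processes $Z$ are continuous and trivial at integer times. We define $a$ by

$$U_{xy}=Z_{xy}\,e^{a_{xy}}Z_{yx}^{-1},\qquad\varepsilon\Phi_x=a_x+Z_x .$$

In $d(V_{xy}^{-1}U_{xy}V_{yx})$ the Stratonovich terms cancel. Hence

$$\partial_te^{a_{xy}}=X_{xy}e^{a_{xy}}-e^{a_{xy}}X_{yx}+Z_{xy}^{-1}b_{xy}Z_{yx},\qquad\partial_ta_x=X_x+b_x,$$

where $b$ is evaluated at $(U,\varepsilon\Phi)$. For small $a$ this is a random ODE

$$\partial_ta=\mathcal F(t;a,h).$$

The function $\mathcal F_e$ depends on $a$ and on the Brownian increments within bounded distance only. It is smooth in $(a,h)$ for small $a$ and $|h|\le1$. The supremum of each derivative over a unit time interval has moments of all orders, because the $\partial_h^lV$ solve linear SDEs. We have $\mathcal F(t;0,0)=0$. Since $d^*d+dd^*$ is the componentwise Laplacian on the cubic lattice, up to sign, we also have $D_a\mathcal F(t;0,0)=\Delta_1$.

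Return to the original units, put $v=a/\varepsilon$, and expand $\mathcal F$ to order six. This gives

$$(\partial_t-\Delta_\varepsilon)v=F[v]+\mathcal E[v],\qquad F=\sum_{(j,k)\in\mathcal J}F^{j,k},\tag{2.2}$$

where $\mathcal J=\{(j,k)\in\mathbb N_0^2:1\le j+k\le6\}\setminus\{(0,1)\}$, the term $\mathcal E$ is the Taylor remainder, and

$$F^{j,k}[v]=\lambda^j\varepsilon^{|j,k|}\,\frac{\partial_h^jD_a^k\mathcal F(0,0)[v,\dots,v]}{j!\,k!},\qquad|j,k|=\frac j2+k-3 .$$

We call $|j,k|$ the *degree* and $n=j+k-1$ the *order* of $(j,k)$.

The mollified equation also has the form (2.2). There $\Delta_\varepsilon=\Delta$, $\mathcal E=0$, $F^{1,0}=\lambda\rho^\varepsilon*\xi$ and $F^{0,2}+F^{0,3}=\mathcal N$. We put $\|v\|_*=\|v\|_\infty$ on the lattice and $\|v\|_*=\|v\|_\infty+\varepsilon\|\nabla_xv\|_\infty$ in the mollified case.

**Definition 2.3.** A *regularised system* is one of these two equations, with the following two modifications.

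*Masses.* We add to the force the term $(\lambda^2C_2+\lambda^4C_4+m)(v+\zeta)$, with $C_2,C_4,m\in\mathfrak M$. Here $\zeta=Z_x/\varepsilon$ at lattice vertices, and $\zeta=0$ on edges and in the mollified case. We include $\lambda^2C_2v$ in $F^{2,1}$ and $(\lambda^4C_4+m)v$ in $F^{4,1}$. The corresponding terms with $\zeta$ go into $F^{3,0}$ and $F^{5,0}$.

*Phases.* The force is zero for $t<0$ and is the one just described on $[0,t_1)$, the *active phase*. After $t_1$ it is either zero (the *heat phase*), or the force on $A$ obtained by setting $\lambda=0$, $m=0$ and $\Phi=0$ (the *flow phase*). We allow $t_1=\infty$. On the lattice we require $t_1\in\varepsilon^2\mathbb N_0\cup\{\infty\}$.

If the $\mathrm{End}_G(\mathfrak g)$ part of the total mass vanishes, the active phase of the lattice system is (2.1), with $c^\varepsilon$ the Higgs part of the total mass. In that case $v=u^\varepsilon$ at the times $\varepsilon^2\mathbb N_0$, as long as $\varepsilon v$ and $V-1$ stay small.

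We work on $\mathbb R^4$ with fields that are periodic in space. We write $z=(t,x)$, $|z|=|t|^{1/2}+|x|$ and $\Lambda=\varepsilon^2\mathbb Z\times\varepsilon\mathbb Z^3$.

**Lemma 2.4.** *Regularised systems have the following properties.*

1. *Without the mass terms, $F^{j,k}$ restricted to a ball of radius $\varepsilon$ is a $k$-linear map from $\|\cdot\|_*$ to $L^\infty$ whose norm is $O(\varepsilon^{|j,k|})$ in every $L^p(\Omega)$.*
2. *Each phase, extended to all times, is invariant in law under $\Lambda$.*
3. *The system is invariant in law under spatial lattice translations, the symmetries of the cube, constant gauge transformations and $\Phi\mapsto-\Phi$. Changing the sign of the noise multiplies $F^{j,k}$ by $(-1)^j$.*
4. *If $\varepsilon\to0$ and $\lambda,t_1$ converge, then $F^{1,0}(\psi)\to\lambda\xi(1_{[0,t_1)}\psi)$ in every $L^p(\Omega)$, uniformly over $C^2$-bounded $\psi$ supported in unit balls.*

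*Proof.* The first three properties follow from the construction. For reflections, note that $a_{yx}=-a_{xy}$ and that the two orientations of an edge play symmetric roles.

Property 4 is clear in the mollified case. On the lattice, $F^{1,0}$ is $\lambda$ times the average of $\xi$ over the cells $[n\varepsilon^2,(n+1)\varepsilon^2)\times Q_e$, plus a term $\lambda\varepsilon^{-1/2}\Delta_\varepsilon\zeta'$. The field $\zeta'$ is centred, has range $O(\varepsilon)$ and has bounded moments. After a summation by parts this term contributes $O(\varepsilon^2)$. ∎

## 3 Renormalised forces

We now solve the recursion (1.2) and show that its solution converges once $C_2$ and $C_4$ are chosen correctly. We write $C^r_\mu$ for the $C^r$ norm computed after a parabolic rescaling by $\mu$.

### 3.1 A recursive formulation

Let $P^\varepsilon$ be the heat kernel of $\Delta_\varepsilon$. On the lattice we extend it to $\mathbb R^4$ by Lemma A.1, with a large number $\bar r$ of derivatives. Let $\chi$ be a smooth cutoff, radial in $x$ and equal to one on a large ball, and set

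$$K_\mu(t,x)=P^\varepsilon(t,x)\,\chi(t/\mu^2,x/\mu),\qquad\dot K_\mu=\partial_\mu K_\mu,\qquad\varepsilon\le\mu\le1 .$$

Kernels act by convolution. The kernel $\dot K_\mu$ is supported in $\{t\ge0,\ |z|\lesssim\mu\}$, satisfies $\|\dot K_\mu\|_{C^{\bar r}_\mu}\lesssim\mu^{-4}$, and converges as $\varepsilon\to0$. Moreover $\|K_\varepsilon g\|_*\lesssim\varepsilon^2\|g\|_\infty$.

We define $F_\mu=\sum_{\mathcal J}F_\mu^{j,k}$ by (1.2), read degree by degree. Thus $F^{j,k}_\mu[\phi]$ is the sum of all terms obtained from some $F^{j_0,k_0}$ by filling each argument with $\phi$ or with some $K_\mu F_\mu^{j_i,k_i}[\phi]$, such that $j_0+\sum j_i=j$ and $\phi$ occurs $k$ times in total. Orders add under this operation, and $F^{j_0,k_0}$ has order at least one if $k_0\geq1$. The recursion is therefore triangular. Degrees also add, with an extra $2$ for each kernel.

**Proposition 3.1.** *For $(j,k)\in\mathcal J$,*

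$$\partial_\mu F_\mu^{j,k}[\phi]=\sum_{\substack{j_1+j_2=j\\k_1+k_2=k+1}}DF_\mu^{j_1,k_1}[\phi]\big(\dot K_\mu F_\mu^{j_2,k_2}[\phi]\big).\tag{3.1}$$

*All indices on the right precede $(j,k)$ in the lexicographic order on $(n,j)$.*

*Proof.* Differentiate (1.2) in $\mu$, and separately in $\phi$ in the direction $\dot K_\mu F_\mu[\phi]$. Both $\partial_\mu F_\mu[\phi]$ and $DF_\mu[\phi](\dot K_\mu F_\mu[\phi])$ solve the triangular equation

$$Y=DF\big[\phi+K_\mu F_\mu[\phi]\big]\big(\dot K_\mu F_\mu[\phi]+K_\mu Y\big),$$

so they agree. On the right of (3.1) we have $n_1+n_2=n$ and $n_1\ge1$. Hence $n_2<n$. If $n_1=n$, then $(j_2,k_2)=(1,0)$ and $j_1=j-1$. ∎

We identify $F_\mu^{j,k}$ with a distribution $\Xi(z,y_1,\dots,y_k)$, symmetric in the $y_i$, with values in the $k$-linear maps on $E$. Both $F^{j,k}_\mu$ and $\partial_\mu F_\mu^{j,k}$ have *range* $\mu$, in the following sense:

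- they are supported where $|y_i-z|\lesssim\mu$ and $y_i$ is not later than $z$;
- their restriction to $z$ in a ball of radius $\mu$ depends only on the noise within distance $O(\mu)$ of that ball.

They inherit the symmetries of Lemma 2.4.

A *test function at scale $\mu$* centred at $z_0$ is a function $\Psi(z,y)$ with $\|\Psi\|_{C^r_\mu}\le1$ which vanishes unless $|z-z_0|\le\mu$. We set

$$\|\Xi\|_{\mu,z_0}=\mu^{-5}\sup_\Psi|\Xi(\Psi)|,\qquad|\!|\!|\Xi|\!|\!|_\mu=\sup_{z_0}\big\|\,\|\Xi\|_{\mu,z_0}\big\|_{L^p(\Omega)} .$$

In this section the left side of an inequality may use a larger $r$ than the right side, and the right side may use a larger $p$. The increase in $r$ never depends on $p$ or $\chi$. Since $\mathcal J$ is finite, one value of $r$ works at the end, and we take $\bar r=2r+2$.

**Lemma 3.2.** *Let $\varepsilon\le\nu\le\mu\le1$.*

1. *$|\!|\!|\Xi|\!|\!|_\mu\lesssim|\!|\!|\Xi|\!|\!|_\nu$.*
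2. *If $\Xi_1,\Xi_2$ have range $\mu$, then inserting $\dot K_\mu\Xi_2$ into one argument of $\Xi_1$ gives a distribution of norm $O\big(\mu\,|\!|\!|\Xi_1|\!|\!|_\mu|\!|\!|\Xi_2|\!|\!|_\mu\big)$.*
3. *If $\Xi$ has range $\nu$, then $|\!|\!|\Xi-\mathbb E\Xi|\!|\!|_\mu\lesssim(\nu/\mu)^{5/2}|\!|\!|\Xi|\!|\!|_\nu$.*

*Proof.* A partition of unity in $z$ writes a test function at scale $\mu$ as a sum of $O((\mu/\nu)^5)$ bounded multiples of test functions at scale $\nu$. This proves the first claim.

For the second, we evaluate $\Xi_1\otimes\Xi_2$ on the product of $\Psi$ and $\dot K_\mu$. Applying $\Xi_2$ and then $\Xi_1$ gives the factor $\mu^5\mu^5\mu^{-4}=\mu^5\cdot\mu$.

For the third, fix a deterministic $\Psi$ and use the same partition. The pieces fall into a bounded number of classes, and within each class the values of $\Xi$ are independent. The Marcinkiewicz–Zygmund inequality gives

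$$\|(\Xi-\mathbb E\Xi)(\Psi)\|_{L^p}\lesssim(\mu/\nu)^{5/2}\nu^5|\!|\!|\Xi|\!|\!|_\nu .$$

To take the supremum over $\Psi$ inside the norm, cut $\Psi$ off outside a box of size $O(\mu)$ and expand it in a Fourier series. If $\Psi$ has $4k+5$ more derivatives, its coefficients are summable against the $C^r_\mu$ norms of the modes. We apply the previous bound to each mode. ∎

The same Fourier expansion turns a bound on a multilinear map from $\|\cdot\|_*$ to $L^\infty$ of range $\varepsilon$ into a bound on $|\!|\!|\cdot|\!|\!|_\varepsilon$.

### 3.2 Local parts

Let $\iota\phi(t,x)=-\phi(t,-x)$. This map is the composition of the central symmetry of the cube with $\Phi\mapsto-\Phi$, so it is a symmetry of the system. We have

$$\mathbb EF_\mu^{j,k}=0\quad\text{if $j$ is odd or $k=0$.}\tag{3.2}$$

The first case is Lemma 2.4(3). In the second case each component of the expectation is constant over the sites that carry it, or constant in $x$ in the mollified case, and it changes sign under $\iota$.

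The pairs of non-positive degree not covered by (3.2) are

$$(0,2),\ (2,1)\ \text{ of degree }-1,\qquad(0,3),\ (2,2),\ (4,1)\ \text{ of degree }0 .$$

We call them *relevant*, and for them we put $q=-|j,k|\in\{0,1\}$.

Let $\Xi$ be $F_\mu^{j,k}$ or $\partial_\mu F_\mu^{j,k}$ for a relevant pair. Let $\mathbf p$ be a multi-index in the spatial components of $y$ with $|\mathbf p|\le q$, and put

$$\Xi_{\mathbf p}(\psi)=\mathbb E\,\Xi\big(\psi(z)(y-z)^{\mathbf p}\big).$$

For a single phase extended to all times, $\Xi_{\mathbf p}$ is $\Lambda$-periodic, and we call its mean $c_{\mathbf p}$. For a system with several phases, $c_{\mathbf p}(t)$ is the constant of the phase containing $t$. The *local part* of $\Xi$ is

$$\mathcal L\Xi(\Psi)=\sum_{|\mathbf p|\le q}\int c_{\mathbf p}(t)\,(\partial_y^{\mathbf p}\Psi)(z,z,\dots,z)\,dz .$$

We set $\mathcal L=0$ for pairs that are not relevant. Invariance under $\iota$ gives $c_{\mathbf p}=0$ unless $k+|\mathbf p|$ is odd.

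**Lemma 3.3.** *Let $(j,k)$ be relevant and $\varepsilon\le\nu\le\mu\le1$. Let $\Xi$ be $F_\nu^{j,k}$ or $\partial_\nu F_\nu^{j,k}$. Suppose that $|\!|\!|\Xi|\!|\!|_\nu\le M$, for the given system and for each of its phases extended to all times. Then*

$$|c_{\mathbf p}|\lesssim M\nu^{|\mathbf p|},\qquad|\!|\!|\mathbb E\Xi-\mathcal L\Xi|\!|\!|_\mu\lesssim M(\nu/\mu)^{q+1}.$$

*Proof.* Let $\theta$ be the convolution of an even mollifier at scale $\nu$ with the normalised indicator of the centred fundamental cell of $\Lambda$. Convolution with $\theta$ sends a $\Lambda$-periodic distribution to its mean. Since $|\!|\!|\Xi_{\mathbf p}|\!|\!|_\nu\lesssim M\nu^{|\mathbf p|}$, the first bound follows.

Let $\Psi$ be a test function at scale $\mu$, put $\psi_{\mathbf p}(z)=(\partial_y^{\mathbf p}\Psi)(z,z,\dots,z)$, and write

$$\Psi=\sum_{|\mathbf p|\le q}\psi_{\mathbf p}(z)(y-z)^{\mathbf p}+\Psi' .$$

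Where $|y_i-z|\lesssim\nu$, the remainder $\Psi'$ has $C^r_\nu$ norm $O((\nu/\mu)^{q+1})$. Time increments are covered because $q+1\le2$. So $\Psi'$ contributes $O(M\mu^5(\nu/\mu)^{q+1})$.

It remains to bound $\Sigma(\psi_{\mathbf p})$, where $\Sigma=\Xi_{\mathbf p}-c_{\mathbf p}(t)$. We split it as

$$\Sigma(\psi_{\mathbf p})=\Sigma(\psi_{\mathbf p}-\theta*\psi_{\mathbf p})+\int(\theta*\Sigma)\,\psi_{\mathbf p}.$$

As $\theta$ is even, $\psi_{\mathbf p}-\theta*\psi_{\mathbf p}$ has $C^r_\nu$ norm $O(\mu^{-|\mathbf p|}(\nu/\mu)^2)$. The function $\theta*\Sigma$ is $O(M\nu^{|\mathbf p|})$. It vanishes outside time intervals of length $O(\nu^2)$ around $0$ and $t_1$, because away from these times $\Xi$ agrees with the kernel of a single phase. Both terms are therefore $O(M\mu^5(\nu/\mu)^2)$. ∎

**Lemma 3.4.** *There are unique $C_2^\varepsilon,C_4^\varepsilon\in\mathfrak M$, independent of $\lambda$ and $m$, such that in the active phase*

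$$\mathcal LF_1^{2,1}=0,\qquad\mathcal LF_1^{4,1}=m .$$

*Moreover $\mathcal LF_1^{2,2}=0$ and $\mathcal LF_1^{0,2}+\mathcal LF_1^{0,3}=\mathcal N$. In the flow phase the only local part is $\mathcal N(A,0)$.*

*Proof.* By parity, $\mathcal LF^{2,2}_1=0$, and $\mathcal LF_1^{2,1}$ and $\mathcal LF_1^{4,1}$ contain no derivatives. The last two are thus endomorphisms of $E$ commuting with $G$, with $\Phi\mapsto-\Phi$ and with the symmetries of the cube. The latter act absolutely irreducibly on $\mathbb R^3$, so both endomorphisms belong to $\mathfrak M$.

By the recursion, the first is $\lambda^2$ times the sum of $C_2$ and a term containing no mass. The second is $m$ plus $\lambda^4$ times the sum of $C_4$ and a term depending on $C_2$ only. This determines $C_2$ and then $C_4$.

We have $F_\mu^{0,2}=F^{0,2}$, and by parity this map annihilates constant fields. Hence $F_\mu^{0,3}$ and $F^{0,3}$ agree on constant fields. This proves the claim about $\mathcal N$ in the mollified case.

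On the lattice, scaling shows that $\mathcal LF^{0,2}$ and $\mathcal LF^{0,3}$ do not depend on $\varepsilon$. For smooth $\phi$, Taylor's formula gives

$$\varepsilon^{-3}\mathcal F(\varepsilon\phi,0)\to\Delta\phi+(\mathcal LF^{0,2}+\mathcal LF^{0,3})[\phi]$$

uniformly. We identify this limit in a second way. The plaquette holonomy is $\exp(\varepsilon^2F_{ij}+O(\varepsilon^3))$, where $F_{ij}$ is the curvature. So $S^\varepsilon$ and its first variation converge on smooth fields to those of

$$\int\tfrac12\sum_{i<j}|F_{ij}|^2+\tfrac12\sum_i|\partial_i\Phi+A_i\Phi|^2+\tfrac14|\Phi|^4 .$$

Also $\omega\to-\partial_jA_j$, together with its differences. The limit is therefore minus the gradient of this action, plus the infinitesimal gauge transformation generated by $-\partial_jA_j$. This is $\Delta\phi+\mathcal N(\phi)$. The flow phase is the case $\Phi=0$. ∎

From now on $C_2$ and $C_4$ are those of Lemma 3.4, and $(\lambda,m)$ stays in a bounded set.

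### 3.3 Construction of the renormalised force

**Theorem 3.5.** *For all $\eta>0$, $p<\infty$ and $(j,k)\in\mathcal J$, uniformly in $\varepsilon\le\mu\le1$ and in $t_1$,*

$$|\!|\!|F_\mu^{j,k}|\!|\!|_\mu+\mu\,|\!|\!|\partial_\mu F_\mu^{j,k}|\!|\!|_\mu\lesssim\mu^{|j,k|-\eta}.$$

*The bound of Lemma 2.4(1) holds for $F^{j,k}$, masses included, and for $F_\varepsilon^{j,k}$, with an additional factor $\varepsilon^{-\eta}$.*

*If $\varepsilon\to0$ and $(\lambda,m,t_1)$ converges, then $F_\mu^{j,k}$ converges in $|\!|\!|\cdot|\!|\!|_\mu$ for every $\mu$. The limit depends only on $\xi$, on the limiting parameters and on the type of the last phase. It is the same for all lattice and mollified systems.*

*Proof.* We use induction in the order of Proposition 3.1, simultaneously for systems with several phases and for single phases extended to all times. For $(1,0)$ we have $F_\mu^{1,0}=F^{1,0}$. The bound is Lemma 3.2(3) with $\nu=\varepsilon$, and the convergence follows from Lemma 2.4(4).

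Let $(j,k)\neq(1,0)$, so that $|j,k|\ge-2$, and drop the indices. By (3.1), Lemma 3.2(2) and the induction hypothesis,

$$|\!|\!|\partial_\nu F_\nu|\!|\!|_\nu\lesssim\nu^{|j,k|-1-\eta},$$

and $\partial_\nu F_\nu$ converges for each $\nu$.

*Local part.* For a relevant pair we have

$$\mathcal LF_\mu=\mathcal LF_1-\int_\mu^1\mathcal L\,\partial_\nu F_\nu\,d\nu .$$

The first term is prescribed by Lemma 3.4. Since $|j,k|+|\mathbf p|\le0$, Lemma 3.3 shows that the coefficients of $\mathcal LF_\mu$ are $O(\mu^{|j,k|+|\mathbf p|-\eta})$. They converge by dominated convergence, as they are obtained by testing against the function $\theta$ of that lemma. So $\mathcal LF_\mu$ satisfies the required bound and converges.

*The scale $\varepsilon$.* By the recursion and the induction hypothesis, all terms of $F_\varepsilon$ are $O(\varepsilon^{|j,k|-\eta})$, except possibly the new counterterm when $(j,k)$ is $(2,1)$ or $(4,1)$. The bound on $\mathcal LF_\varepsilon$, with $\lambda=1$ and $m=0$, then gives $|C_2^\varepsilon|\lesssim\varepsilon^{-1-\eta}$, respectively $|C_4^\varepsilon|\lesssim\varepsilon^{-\eta}$. The terms with $\zeta$ occur later in the induction, and they have the right size because $\zeta$ is of order $\varepsilon^{-1/2}$. This proves the bounds at scale $\varepsilon$.

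*The rest.* We claim that for $\nu\le\mu$,

$$|\!|\!|(1-\mathcal L)\partial_\nu F_\nu|\!|\!|_\mu\lesssim\nu^{-1/2-\eta}\mu^{|j,k|-1/2}.\tag{3.3}$$

There are three cases.

- If $|j,k|\ge\frac12$, this is Lemma 3.2(1).
- If the expectation vanishes by (3.2), Lemma 3.2(3) gains a factor $(\nu/\mu)^{5/2}$, and $\frac52\ge\frac12-|j,k|$.
- If $(j,k)$ is relevant, Lemmas 3.2(3) and 3.3 gain a factor $(\nu/\mu)^{1-|j,k|}$.

The same three cases give $|\!|\!|(1-\mathcal L)F_\varepsilon|\!|\!|_\mu\lesssim\varepsilon^{1/2-\eta}\mu^{|j,k|-1/2}$. Now write

$$F_\mu=\mathcal LF_\mu+(1-\mathcal L)F_\varepsilon+\int_\varepsilon^\mu(1-\mathcal L)\partial_\nu F_\nu\,d\nu .$$

For $\eta<\frac12$ this gives the bound on $F_\mu$. As $\varepsilon\to0$ the second term vanishes, and the third converges by (3.3) and dominated convergence. The limit is expressed through $\mathcal LF_1$ and earlier limits only, so it does not depend on the regularisation. ∎

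We need a pathwise version. Fix a horizon $T_0$ and let $\|\Xi\|_\mu$ be the supremum of $\|\Xi\|_{\mu,z}$ over $t\le T_0+1$. The *size* $\mathcal X$ of a system is the maximum of $1$ and the following quantities, the last two also taken over $t\le T_0+1$:

- $\sup_\mu\mu^{\kappa-|j,k|}\|F_\mu^{j,k}\|_\mu$;
- $\varepsilon^{\kappa-|j,k|}$ times the norms of $F^{j,k}$ and $F_\varepsilon^{j,k}$ from $\|\cdot\|_*$ to $L^\infty$;
- on the lattice, $\varepsilon^\kappa$ times the suprema of $\partial_hV$ and of the derivatives of $\mathcal F$ of order at most seven.

For the limiting objects, which we label by $\varepsilon=0$, only the first quantity is used.

**Corollary 3.6.** *The size has moments of all orders, uniformly in $\varepsilon\ge0$. As $\varepsilon\to0$, the last two quantities tend to zero in probability, and so does*

$$\sup_{\varepsilon\le\mu\le1}\mu^{\kappa-|j,k|}\big\|F_\mu^{j,k}-\lim F_\mu^{j,k}\big\|_\mu .$$

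*Proof.* Apply Theorem 3.5 with $\eta=\kappa/4$. The supremum over $z$ at scale $\mu$ costs a factor $\mu^{-5/p}$. The supremum over $\mu$ in a dyadic interval is controlled by one endpoint and the integral of $\partial_\mu F_\mu$. For large $p$ a factor $\mu^{\kappa/2}$ remains. It allows summation over dyadic scales and makes the small scales uniformly negligible. On the other scales we use the convergence in Theorem 3.5. ∎

The $F_\mu^{j,k}$ are polynomials of bounded degree in $(\lambda,m)$. By interpolation, the corollary holds uniformly over bounded sets of these parameters, including complex $m$. Every sequence $\varepsilon\to0$ has a subsequence along which the convergence is almost sure and the sizes are almost surely bounded.

## 4 Link with the solution

This section is deterministic. We show that the solution depends continuously on the renormalised force. Constants may depend on $T_0$, on $u_0$ and on the bound $M$ below.

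### 4.1 A priori bounds

Let $w(t)=e^{t\Delta_\varepsilon}u_0$, regarded as a function on $\mathbb T^3$. We extend it to $t<0$ by its Taylor polynomial in $t$ times a cutoff. Then $w$ is bounded in $C^r$ and converges as $\varepsilon\to0$. For a solution $v$ of (2.2) we put

$$f=1_{t>0}(\partial_t-\Delta_\varepsilon)v,\qquad\phi_\mu=w+(P^\varepsilon-K_\mu)f,\qquad R_\mu=f-F_\mu[\phi_\mu].$$

Thus $v=\phi_\mu+K_\mu f$. Since $\partial_\mu\phi_\mu=-\dot K_\mu f$, Proposition 3.1 gives

$$\partial_\mu R_\mu=H_\mu[\phi_\mu]+DF_\mu[\phi_\mu](\dot K_\mu R_\mu),\tag{4.1}$$

where $H_\mu$ is the sum of the terms $DF_\mu^{j_1,k_1}(\dot K_\mu F_\mu^{j_2,k_2})$ with $n_1+n_2\ge6$.

For a distribution $g$ vanishing on $t<0$, define $\|g\|_{\mu,T}$ as $\|g\|_\mu$, but using only test functions supported in $t\le T$. Define $\|g\|'_{\mu,T}$ in the same way with $r+1$ derivatives. We set

$$[g]_T=\sup_{\varepsilon\le\mu\le1}\mu^{\gamma}\|g\|'_{\mu,T},\qquad\gamma=\tfrac52+2\kappa .$$

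For a function $\phi$, let $|\phi|_{\mu,T}$ be its $C^r_\mu$ norm on $\{t\le T\}$. We use two estimates:

$$|\dot K_\mu g|_{\mu,T}\lesssim\mu\|g\|'_{\mu,T},\qquad\|F_\mu^{j,k}[\phi_1,\dots,\phi_k]\|_{\mu,T}\lesssim\|F_\mu^{j,k}\|_\mu\prod_i|\phi_i|_{\mu,T}.$$

The first holds because $\dot K_\mu$ is supported in $t\ge0$. For the second, extend the $\phi_i$ beyond $T$ by a reflection of order $r$. By causality the left side does not depend on the extension.

Writing $\phi_\mu=w+(P^\varepsilon-K_1)f+\int_\mu^1\dot K_\nu f\,d\nu$, we obtain

$$|\phi_\mu|_{\mu,T}\lesssim\mu^{-1/2-2\kappa}(1+[f]_T).\tag{4.2}$$

For $\varepsilon=0$, a *solution on $[0,T]$* is by definition a distribution $f$, vanishing on $t<0$, such that $[f]_T<\infty$ and $\|R_\mu\|_{\mu,T}\to0$ as $\mu\to0$. Equation (4.1) holds in this case too.

**Lemma 4.1.** *Let $\mathcal X\le M$ and let $\varepsilon\ge0$ be small enough in terms of $M$. A solution with $[f]_T\le M$ satisfies, for $\varepsilon\le\mu\le1$,*

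$$\|R_\mu\|_{\mu,T}\lesssim\mu^{1/4},\qquad\|f\|_{\mu,T}\lesssim\mu^{\kappa-\gamma}.$$

*If $\varepsilon>0$, then also $\|R_\varepsilon\|_\infty\lesssim\varepsilon^{1/4}$ and $\|v\|_*\lesssim\varepsilon^{-1/2-2\kappa}$ on $[0,T]$. In particular $v$ can be continued as long as $[f]_T\le M$.*

*Proof.* By (4.2), a term of order $n$ evaluated at $\phi_\mu$ has size $\mu^{(n-5)/2}$, up to a loss that is a power $\mu^{-\kappa}$. In all the terms below the total loss is at most $\mu^{-100\kappa}\le\mu^{-1/4}$.

Let $\varepsilon>0$, and work up to the first time at which $\|v\|_*$ reaches $\varepsilon^{-1/2-3\kappa}$. Put $\tilde v=\phi_\varepsilon+K_\varepsilon F_\varepsilon[\phi_\varepsilon]$. Then $\|\tilde v\|_*\lesssim\varepsilon^{-1/2-2\kappa}$ and $v-\tilde v=K_\varepsilon R_\varepsilon$. We decompose

$$R_\varepsilon=\mathcal E[v]+\big(F[\tilde v]-F_\varepsilon[\phi_\varepsilon]\big)+\big(F[v]-F[\tilde v]\big).$$

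The first term is $O(\varepsilon^{-3-\kappa}\varepsilon^{7(1/2-3\kappa)})$ in $L^\infty$. By (1.2), the second consists of terms of order at least six. Both are therefore $O(\varepsilon^{1/4})$. The third is $O(\varepsilon^{-7/4}\|v-\tilde v\|_*)=O(\varepsilon^{1/4}\|R_\varepsilon\|_\infty)$ and can be absorbed. Hence $\|R_\varepsilon\|_\infty\lesssim\varepsilon^{1/4}$ and $\|v\|_*\lesssim\varepsilon^{-1/2-2\kappa}$, so the threshold is not reached. A bound on $\|v\|_*$ allows continuation, for the ODE and for the mollified PDE alike.

For all $\varepsilon\ge0$, the power counting gives

$$\|H_\nu[\phi_\nu]\|_{\nu,T}\lesssim\nu^{-3/4},\qquad\|DF_\nu[\phi_\nu](\dot K_\nu g)\|_{\nu,T}\lesssim\nu^{-3/4}\|g\|_{\nu,T}.$$

Integrating (4.1), and using the partition of unity of Lemma 3.2(1), we get

$$\|R_\mu\|_{\mu,T}\lesssim\varepsilon^{1/4}+\int_\varepsilon^\mu\nu^{-3/4}\big(1+\|R_\nu\|_{\nu,T}\big)d\nu .$$

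Gronwall's lemma gives the bound on $R_\mu$. Finally $f=F_\mu[\phi_\mu]+R_\mu$. The term $F^{1,0}$ is $O(\mu^{-5/2-\kappa})$ and all other terms are $O(\mu^{-9/4})$. ∎

**Lemma 4.2.** *For $0\le\tau\le1$,*

$$[g]_{T+\tau}\le[g]_T+C\tau^{\kappa/2}\sup_\mu\mu^{\gamma-\kappa}\|g\|_{\mu,T+\tau}.$$

*The same holds if all suprema are restricted to $\mu\ge\mu_0$.*

*Proof.* Let $\psi$ be a test function for $\|\cdot\|'_{\mu,T+\tau}$, and let $\psi_\tau$ be its translate by $\tau$ into the past. Then $\psi_\tau$ is a test function for $\|\cdot\|'_{\mu,T}$. The difference $\psi-\psi_\tau$ is supported in two balls of radius $\mu$, and its $C^r_\mu$ norm is $O(\min(1,\tau/\mu^2))=O(\tau^{\kappa/2}\mu^{-\kappa})$. ∎

In particular $T\mapsto[f]_T$ is continuous for every solution.

### 4.2 Convergence of solutions

The *data* of a system are the $F_\mu^{j,k}$, the $\dot K_\mu$, the kernel $P^\varepsilon-K_1$ and $w$. For two sets of data and $\mu_0\ge\varepsilon\vee\varepsilon'$, let $d(\mu_0)$ be the sum of the following distances, where $\delta$ denotes the difference:

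- $\sup_{\mu\ge\mu_0}\mu^{\kappa-|j,k|}\|\delta F_\mu^{j,k}\|_\mu$, summed over $\mathcal J$;
- $\sup_{\mu\ge\mu_0}\mu^4\|\delta\dot K_\mu\|_{C^{\bar r}_\mu}$;
- the $C^{\bar r}$ norm of $\delta(P^\varepsilon-K_1)$ with weight $(1+|x|)^4$, and the $C^r$ norm of $\delta w$, both on $t\le T_0+1$.

Data *converge* if their sizes are bounded and $d(\mu_0)\to0$ for every $\mu_0>0$. *Limiting data* are limits of regularised data with $\varepsilon\to0$.

**Lemma 4.3.** *If two solutions satisfy the assumptions of Lemma 4.1, then*

$$\sup_{\mu_0\le\mu\le1}\mu^\gamma\|\delta f\|'_{\mu,T}\lesssim d(\mu_0)+\mu_0^{1/4},$$

*with a constant independent of $\mu_0$.*

*Proof.* Let $e(T')$ be the left side with $T'\le T$ in place of $T$, and let $\bar d$ be the right side. As for (4.2), we have $|\delta\phi_\mu|_{\mu,T'}\lesssim\mu^{-1/2-2\kappa}(e(T')+\bar d)$.

We take the difference of the two equations (4.1) and integrate from $\mu_0$, where both remainders are $O(\mu_0^{1/4})$. The estimates of Lemma 4.1 and Gronwall's lemma give $\|\delta R_\mu\|_{\mu,T'}\lesssim e(T')+\bar d$. Consequently

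$$\|\delta f\|_{\mu,T'}\lesssim\mu^{\kappa-\gamma}(e(T')+\bar d).$$

By Lemma 4.2, $e(T'+\tau)\le e(T')+C\tau^{\kappa/2}(e(T'+\tau)+\bar d)$. For $\tau$ small in terms of $M$, this gives $e(T'+\tau)\le2e(T')+\bar d$. We iterate, starting from $e(0)=0$. ∎

**Proposition 4.4.** *Limiting data have a unique maximal solution $f$, defined up to a time $T^*>0$. If $T^*<T_0$, then $[f]_T\to\infty$ as $T\uparrow T^*$.*

*Suppose that a sequence of regularised data with $\varepsilon\to0$, or of limiting data, converges to these data. Then for every $T<T^*$ the corresponding solutions $f_l$ eventually exist on $[0,T]$, and $[f_l-f]_T\to0$.*

*Proof.* Uniqueness is Lemma 4.3 with $\mu_0\to0$. For the rest, consider first a sequence of regularised data. We make two observations.

(a) Suppose that $f$ is a solution on $[0,T]$. Compare $f_l$ with $f$ up to the first time at which $[f_l]$ reaches $[f]_T+1$. By Lemma 4.1, the scales below $\mu_0$ contribute $O(\mu_0^\kappa)$ to $[f_l-f]$. By Lemma 4.3, the others contribute $O(d(\mu_0)+\mu_0^{1/4})$. So for large $l$ that time exceeds $T$, and $[f_l-f]_T\to0$.

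(b) Suppose that $[f_l]_T\le M$ for large $l$. Lemmas 4.1 and 4.2 give $[f_l]_{T+\tau}\le M+1$, for some $\tau>0$ depending only on $M$ and the sizes. By Lemma 4.3 the $f_l$ converge on $[0,T+\tau]$. The bounds of Lemma 4.1 pass to the limit, which is therefore a solution.

Observation (b) with $T=0$ gives local existence. Together, (a) and (b) show that a solution with $[f]_T\le M$ extends by a time depending only on $M$ and the sizes. This is the explosion criterion. Once it is known, (a) applies to sequences of limiting data as well. ∎

The horizon $T_0$ is arbitrary, so this defines $T^*\in(0,\infty]$. The limiting field is $u=w+P^0f$, where $P^0$ is the continuum heat kernel. Since $f=(\partial_t-\Delta)(u-w)$, divergence of $[f]_T$ forces divergence of the space-time $\mathcal C^{-1/2-2\kappa}$ norm of $u$.

**Corollary 4.5.** *In the situation of Proposition 4.4, suppose that the system with $t_1=\infty$ lives beyond a time $t$. Consider the systems whose active phase ends at times $t_1\to t$.*

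1. *With a heat phase, there is $u(t)\in\mathcal C^{-1/2-2\kappa}$ such that $\|v(t_1);u(t)\|_\varepsilon\to0$ for lattice systems, and $v(t_1)\to u(t)$ in $\mathcal C^{-1/2-4\kappa}$ for mollified systems.*
2. *With a flow phase, the limit lives up to a time $t+S_t^*>t$. On compact subintervals of $(t,t+S_t^*)$ it is continuous and the solutions converge uniformly. This also holds for sequences of limiting data.*

*Proof.* Up to $t_1$ the solutions agree with those for $t_1=\infty$. By observation (b), they remain bounded in $[\cdot]_{t+\tau}$ for some $\tau>0$.

In the heat phase, $f$ vanishes after $t_1$. Multiplying test functions by a cutoff in time shows that $[f]_{T_0}$ is bounded. For $s\ge C\mu^2$, the term $K_\mu f$ vanishes at time $t_1+s$, so

$$e^{s\Delta_\varepsilon}v(t_1)=\phi_\mu(t_1+s).$$

Take $\mu$ comparable to $\sqrt s$. By (4.2) this expression is $O(s^{-1/4-\kappa})$. For $s\lesssim\varepsilon^2$ the same bound follows from the bound on $\|v\|_*$. By Proposition 4.4 it converges uniformly for $s$ bounded away from zero. The limit solves the heat equation and is $O(s^{-1/4-\kappa})$, so it has an initial value $u(t)\in\mathcal C^{-1/2-2\kappa}$. The first claim follows.

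On a compact interval inside the flow phase, for small $\mu$, the force $F_\mu$ contains only terms with $j=0$ and $k\ge2$. Suppose that $\phi_\mu$ is $O(\mu^{-\sigma})$ in $C^r_\mu$ there, with $0\le\sigma<1$. Then on a slightly smaller interval $f=F_\mu[\phi_\mu]+R_\mu$ is $O(\mu^{-1-2\sigma-\kappa})$ at scale $\mu$. For $\mu=\varepsilon$ this bound holds in $L^\infty$.

Starting from $\sigma=\frac12+2\kappa$ and applying the kernels $\dot K_\nu$, we obtain $\sigma=5\kappa$. A second application shows that $f$ is $O(\mu^{-1-11\kappa})$ at scale $\mu$. Hence

$$v-\phi_\mu=K_\varepsilon f+\int_\varepsilon^\mu\dot K_\nu f\,d\nu=O(\mu^{1/2})$$

uniformly. Since $\phi_\mu$ converges uniformly for each fixed $\mu$, the second claim follows. ∎

## 5 The mass of the gauge field

So far the lattice system contains a counterterm for the gauge field, which is absent from (2.1). We write

$$\mathsf m^\varepsilon(\lambda)=-\lambda^2C_{2,A}^\varepsilon-\lambda^4C_{4,A}^\varepsilon\in\mathrm{End}_G(\mathfrak g).$$

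The dynamic (2.1) is the lattice system with $m_A=\mathsf m^\varepsilon(\lambda)$. To apply the previous sections we need this quantity to converge.

**Theorem 5.1.** *The polynomials $\mathsf m^\varepsilon$ converge as $\varepsilon\to0$. Their limit $\mathsf m$ does not depend on $\mathfrak s$ or $\mathrm{Log}$.*

We first recall gauge covariance on the lattice and find observables that detect a mass. We then prove Theorem 5.1 and deduce the main theorem.

### 5.1 Gauge covariance

**Proposition 5.2.** *The law of the process of gauge orbits of (2.1) depends only on the initial orbit, and is unchanged if $\omega$ is removed. The same holds for the orbits of $U$ if (2.1) is followed by a flow phase.*

*Proof.* Let $\partial_tg_x=-g_x\omega_x$, with an arbitrary deterministic $g(0)$. The process $g$ is adapted and of finite variation. The transformed configuration $(g_xU_{xy}g_y^{-1},g_x\Phi_x)$ solves (2.1) without $\omega$, driven by $\mathrm{Ad}_{g_x}dB_{xy}$ and $g_x\,dB_x$. Here we use that $S^\varepsilon$ is gauge invariant and that $c^\varepsilon$ commutes with $G$. The new noises are again independent standard Brownian motions, and we conclude by uniqueness in law. In the flow phase the same transformation gives the gradient flow. ∎

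In the rest of the proof of Theorem 5.1 we take $m_\Phi=0$, write $m$ for $m_A$, and use $t_1=1$ followed by a flow phase. For $Y\in\mathfrak g$, let $\mathcal W_Y$ be the trace of the holonomy along the first coordinate circle at time $2$, for the initial condition

$$A=Y\,dx_1,\qquad\Phi=0 .$$

Call $(X,Y)$ *admissible* if $[X,Y]=0$ and $e^X=1$. The lattice initial conditions for $Y$ and $Y+X$ are then related by the periodic gauge transformation $g_x=e^{-x_1X}$. By Proposition 5.2, the variables $\mathcal W_Y$ and $\mathcal W_{Y+X}$ have the same law under (2.1).

For $\lambda=0$, the mollified system has the explicit solution $A=e^{(t\wedge1)m}Y\,dx_1$, $\Phi=0$. The limit therefore exists for all times, and

$$\mathcal W_{Y+X}-\mathcal W_Y=\mathrm{tr}\exp(e^m(Y+X))-\mathrm{tr}\exp(e^mY)=\mathrm{tr}(e^Y\,mX)+O(|m|^2).\tag{5.1}$$

**Lemma 5.3.** *There are finitely many admissible pairs $(X_\alpha,Y_\alpha)$ such that the linear map $\ell(m)=\big(\mathrm{tr}(e^{Y_\alpha}mX_\alpha)\big)_\alpha$ is injective on $\mathrm{End}_G(\mathfrak g)$.*

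*Proof.* Let $m\ne0$. The elements $X$ with $e^X=1$ span the Lie algebra of each maximal torus, hence all of $\mathfrak g$. Choose one with $mX\neq0$. By equivariance $[X,mX]=m[X,X]=0$, so $(X,s\,mX)$ is admissible for all real $s$. The derivative of $\mathrm{tr}(e^{s\,mX}mX)$ at $s=0$ is $\mathrm{tr}((mX)^2)$, which is negative because $mX$ is skew-Hermitian and non-zero. So these functionals separate points, and finitely many suffice. ∎

We write $\Theta(\lambda,m)=(\mathcal W_{Y_\alpha+X_\alpha}-\mathcal W_{Y_\alpha})_\alpha$ for the limiting system, whenever all these solutions live beyond time $2$. By Corollary 4.5(2), it is the limit of the corresponding quantities for regularised systems. By (5.1), $\Theta(0,m)=\ell(m)+O(|m|^2)$.

### 5.2 Identification of the mass

*Proof of Theorem 5.1.* **Boundedness.** Choose $m_0>0$ so small that $\Theta(0,m)\ne0$ whenever $|m|=m_0$. Suppose that the coefficients of $\mathsf m^\varepsilon$ diverge along a sequence. Then $\sup_{[0,\lambda_0]}|\mathsf m^\varepsilon|\to\infty$ for every $\lambda_0>0$. Since $\mathsf m^\varepsilon(0)=0$, there are $\lambda_\varepsilon\to0$ with $|\mathsf m^\varepsilon(\lambda_\varepsilon)|=m_0$. Along a subsequence, $\mathsf m^\varepsilon(\lambda_\varepsilon)$ converges to some $m$.

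The dynamic (2.1) with noise strength $\lambda_\varepsilon$ is then a sequence of regularised systems whose parameters converge to $(0,m)$. Its Wilson loops converge in probability to deterministic limits. As $\mathcal W_{Y_\alpha}$ and $\mathcal W_{Y_\alpha+X_\alpha}$ have the same law, we get $\Theta(0,m)=0$. This is a contradiction.

**Regularity in the mass.** We now allow complex $m$ with $|m|\le1$. The mollified system is polynomial, so it makes sense for complexified fields, and Section 4 applies to it unchanged.

The limiting data are polynomial in $(\lambda,m)$. By Corollary 3.6 there is a random variable $\mathcal Y$, with moments of all orders, such that the data at $(\lambda,m)$ are within distance $\lambda\mathcal Y$ of the deterministic data at $(0,m)$. This holds for all $\lambda\le1$, all $|m|\le1$ and all $\mu_0$. Put $\Omega_\lambda=\{\mathcal Y\le\lambda^{-1/2}\}$. Then $\mathbb P(\Omega_\lambda^c)=O(\lambda^5)$.

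We apply Proposition 4.4 and Corollary 4.5(2) to sequences of limiting data, and use compactness in $m$. For small $\lambda$, all the solutions then live beyond time $2$ on $\Omega_\lambda$, and

$$\sup_{|m|\le1}|\Theta(\lambda,m)-\Theta(0,m)|\le o(1)\quad\text{on }\Omega_\lambda,$$

where $o(1)$ is deterministic and tends to zero with $\lambda$.

For the mollified system, the Wilson loops are holomorphic in $m$. Along a subsequence they converge almost surely on $\Omega_\lambda$. The convergence is uniform in $m$, because Proposition 4.4 allows $m$ to vary along the sequence. So $\Theta(\lambda,\cdot)$ is holomorphic on $\Omega_\lambda$. Cauchy's estimate now gives

$$\Theta(\lambda,m)-\Theta(\lambda,m')=\ell(m-m')+o(|m-m'|)\tag{5.2}$$

as $\lambda,m,m'\to0$, uniformly on $\Omega_\lambda$.

**Uniqueness.** Let $\mathsf m$ and $\mathsf m'$ be two limit points, possibly for different choices of $\mathfrak s$ and $\mathrm{Log}$. Lattice Wilson loops are bounded by $N$, and the differences defining $\Theta$ have mean zero on the lattice. They converge in probability on $\Omega_\lambda$. Hence

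$$\big|\mathbb E[\Theta(\lambda,\mathsf m(\lambda));\Omega_\lambda]\big|\lesssim\mathbb P(\Omega_\lambda^c)=O(\lambda^5),$$

and the same holds for $\mathsf m'$. We subtract the two estimates and use (5.2). Since $\ell$ is injective, we find $\mathsf m(\lambda)-\mathsf m'(\lambda)=O(\lambda^5)$. Both are polynomials of degree at most four, so they are equal. ∎

*Proof of Theorem 2.1.* Take the limiting data with parameters $\lambda$, $m=(\mathsf m(\lambda),m_\Phi)$ and $t_1=\infty$. Let $T^*$ be their explosion time, and let $u(t)$ and $S_t^*$ be given by Corollary 4.5. By Theorem 3.5 these are functions of $\xi$.

Let $c_2^\varepsilon$ and $c_4^\varepsilon$ be the Higgs parts of the lattice constants of Lemma 3.4. Then (2.1) is the lattice system with mass $(\mathsf m^\varepsilon(\lambda),m_\Phi)$, and this mass converges to $m$ by Theorem 5.1. By Corollary 3.6, every sequence $\varepsilon\to0$ has a subsequence along which the data converge almost surely.

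The bound on the size and Lemma 4.1 show that $V-1$ and $\varepsilon v$ are uniformly small. So the transformation of Section 2.2 is valid, and $v(t_\varepsilon)=u^\varepsilon(t_\varepsilon)$. Part 1 is now Corollary 4.5(1) with $t_1=t_\varepsilon$. Part 2 is the same statement for the mollified system, with $C^\varepsilon=\lambda^2C_2^\varepsilon+\lambda^4C_4^\varepsilon+m$.

For part 3, the configuration $U^\varepsilon(t,s)$ is gauge equivalent to $e^{\varepsilon v}$ at time $t_\varepsilon+s$, for the system with a flow phase. By Corollary 4.5(2), the gauge field converges uniformly to a continuous limit. Its line integrals along $\gamma^\varepsilon$ then converge uniformly and have bounded variation, so the holonomies converge. The last assertion is Proposition 5.2. ∎

## 6 Examples of lattice models

**The Wilson action.** Take $|X|^2=-\mathrm{tr}X^2$ and $\mathfrak s(g)=\mathrm{Re}\,\mathrm{tr}(1-g)$. For $\mathbb V=\{0\}$ there is no parameter to adjust. The Langevin dynamic of Wilson's lattice gauge theory, for instance with group $SU(2)$ or $SU(3)$, converges at inverse coupling $2/(\lambda^2\varepsilon)$.

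**The Manton action.** Take a plaquette action equal to $\frac12\mathrm{dist}(1,g)^2$ near the identity. On the events considered, all plaquette variables stay in a neighbourhood of $1$ that shrinks with $\varepsilon$, so the values elsewhere play no role. The limit is the same as for the Wilson action.

**Higgs models.** The theorem covers the abelian Higgs model, with $G=U(1)$ and $\mathbb V=\mathbb C$, whose limit is nonlinear. It also covers $SU(2)$ with a fundamental or adjoint Higgs field. In each case the only counterterm is the Higgs mass, and the proof of Theorem 3.5 gives $|c_2^\varepsilon|\lesssim\varepsilon^{-1-\eta}$ and $|c_4^\varepsilon|\lesssim\varepsilon^{-\eta}$ for every $\eta>0$.

## Appendix A. The discrete heat kernel

An extension of the following kind appears in [HM]. We include a proof, since we also need its symmetry and convergence. Here $|a|$ is the parabolic length of a multi-index.

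**Lemma A.1.** *For every $\bar r$ there are $c>0$ and extensions $P^\varepsilon$ of the lattice heat kernels to $\mathbb R^4$ with the following properties. They vanish for $t<0$ and are invariant under the symmetries of the cube. They are of class $C^{\bar r}$ on $\{|z|\ge c\varepsilon\}$, where their derivatives satisfy $|\partial^aP^\varepsilon(z)|\lesssim|z|^{-3-|a|}$. For bounded $t$ and $|x|\geq1$, these derivatives are $O(|x|^{-5})$. Finally, $P^\varepsilon\to P^0$ in $C^{\bar r}_{\mathrm{loc}}(\mathbb R^4\setminus\{0\})$.*

*Proof.* For $x\in\varepsilon\mathbb Z^3$ and $t\ge0$, the kernel is

$$p_t(x)=(2\pi)^{-3}\int_{[-\pi/\varepsilon,\pi/\varepsilon]^3}e^{ikx-t\Omega(k)}dk,\qquad\Omega(k)=2\varepsilon^{-2}\sum_i(1-\cos\varepsilon k_i)\gtrsim|k|^2 .$$

Let $D^a$ be a product of time derivatives and spatial difference quotients, and put $L=\sqrt t\vee\varepsilon$. The integrand is periodic, so integration by parts in $k$ gives, for every $M$,

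$$|D^ap_t(x)|\lesssim L^{-3-|a|}(1+|x|/L)^{-M}.$$

Choose an even $\varphi\in C_c^\infty(\mathbb R)$ with $\varphi(n)=1_{n=0}$ on the integers, whose integer translates reproduce polynomials of degree at most $\bar r+1$. Such a function is obtained by gluing Lagrange interpolants with a smooth partition of unity. We set

$$P^\varepsilon(t,x)=1_{t\ge0}\sum_{y\in\varepsilon\mathbb Z^3}p_t(y)\prod_i\varphi\big((x_i-y_i)/\varepsilon\big).$$

Its derivatives of order at most $\bar r+1$ are bounded by nearby difference quotients of the same order. This gives the stated bounds.

Since $\partial_t^lp_0=\Delta_\varepsilon^lp_0$ vanishes for $|x|>l\varepsilon$, the extension is $C^{\bar r+1}$ across $t=0$ where $|x|\ge c\varepsilon$. For $t>0$ it converges pointwise, by dominated convergence in the Fourier integral. The Arzelà–Ascoli theorem gives convergence of the derivatives. ∎
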